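\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\OT}{OT}
\DeclareMathOperator{\Poi}{Poi}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\dv}{div}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{\bf Estimating Optimal Transport with Fewer Samples\\ than the Plug-in Estimator}
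\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that empirical optimal transport (OT) is not minimax rate optimal in two basic settings. On a space with $N$ points, the plug-in estimator needs of order $N$ observations. We prove that, for every bounded cost matrix, the OT cost can be estimated consistently from $o(N)$ observations. The gain is of smaller order than every power of $\log N$ as the required error tends to zero: for each $\gamma>0$ there are metrics for which a fixed accuracy is unattainable with $N/(\log N)^\gamma$ observations. On $[0,1]^d$ we prove that the minimax risk for estimating the Wasserstein distance $W_p$ is $o(n^{-1/d})$ whenever $d>2p>2$, without any assumption on the two measures. Thus the logarithmic gap between the known bounds cannot be closed in favour of the plug-in rate. For $W_1$ we obtain the same improvement up to a vanishing relative error. As a consequence, relevant effects in any factorial design can be tested at sample sizes for which the empirical OT statistic is dominated by its bias.
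\end{abstract}

\section{Introduction}\label{sec:intro}

Quantifying how much several distributions differ is a basic task of data analysis, and optimal transport (OT) does this in a way that respects the geometry of the data. \citet{Groppe2025} built an analysis of variance on this idea. For probability measures $\mu=[\mu^1,\dots,\mu^\K]^\top$ on a finite metric space and a contrast matrix $L$, they measure the violation of the hypothesis $L\mu=0$ by OT between signed measures. Their test (FDOTT) evaluates this quantity at the empirical measures, and their limit laws apply when the ground space is fixed and the sample sizes grow.

Often, however, the number $N$ of support points is not small compared with the sample size $n$, or the ground space is continuous. Empirical OT is then strongly biased. Its worst-case error is of order $\min(1,\sqrt{N/n})$ on $N$ points, and of order $n^{-1/d}$ for the Wasserstein distance $W_p$ on $[0,1]^d$ with $d>2p$ \citep{Dudley1969,Fournier2015}. It is natural to ask whether any estimator does better. For the discrete metric, where OT is the total variation distance, $N/\log N$ observations suffice \citep{Valiant2011,Jiao2018}. This uses that total variation is a sum of univariate functions, each of which can be approximated by a polynomial. A general OT cost is the value of a linear program and has no such decomposition. For $W_p$ the minimax risk is known to lie between $(n\log n)^{-1/d}$ and $n^{-1/d}$ \citep{NilesWeed2022}. To our knowledge, no estimator has been shown to improve on the plug-in rate in either setting. We prove that such estimators exist in both.

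\subsection{Optimal Transport and Effect Sizes}

For a cost $c$ and measures $\mu,\nu$ of equal mass, let $\OT_c(\mu,\nu)=\min_\pi\int c\,d\pi$, the minimum being over all couplings. On $[0,1]^d$ we write $W_p=\OT_c^{1/p}$ for $c(x,y)=|x-y|^p$, $p\ge1$. The cost is always known. An \emph{estimator} is a function of two independent i.i.d.\ samples of size $n$, one from $\mu$ and one from $\nu$.

In a factorial design we observe independent samples of sizes $n_1,\dots,n_\K$ from $\mu^1,\dots,\mu^\K$, and we put $n_\star=\min_kn_k$. Let $c$ be a metric and $L$ a matrix with zero row sums. Up to scaling, the FDOTT statistic is the plug-in estimator of the \emph{effect size}
\begin{equation}\label{eq:effect}
 \Theta_L(\mu)=\sum_m\OT_c\bigl([L\mu]_m^+,[L\mu]_m^-\bigr),
\end{equation}
where $\pm$ denotes the Jordan decomposition. We write $\|L\|=\sum_{m,k}|L_{mk}|$.

\subsection{The Proposed Approach}

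We do not try to correct the bias of the plug-in estimator. By the minimax theorem, it is enough to show that the posterior distribution of the OT cost concentrates, whatever the prior. Let $A$ be the event that the cost lies below its posterior median. We show that a typical instance admits a plan that is almost as cheap as the optimal plans on $A$. There are three steps.

First, after a random amount of data, conditioning on $A$ hardly changes the posterior law of the unknown masses in a typical small window. The same holds for any side information of small entropy (Lemma~\ref{lem:pin}).

Second, we take the conditional expectation of the optimal plan given $A$ and the masses in a window. This is a local rule for building a plan. By the first step, the rule remains almost feasible, at almost the same cost, when it is applied outside $A$. For bounded costs this completes the proof.

Third, in Euclidean space a small violation of the marginals can be expensive, because the dual potentials are unbounded on the relevant scale. We therefore treat a coarse version of the potential as further side information, and remove the rest of it by summation by parts.

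\subsection{Theory: Main Results}

Let $n^*(N,\eps)$ be the smallest sample size at which, for every $c\in[0,1]^{N\times N}$, some estimator of $\OT_c$ has worst-case mean absolute error at most $\eps$. Theorems~\ref{thm:finite} and~\ref{thm:lower} show that
\[
 n^*(N,\eps)=o(N)\quad\text{for every }\eps>0,
 \qquad\text{while}\qquad
 \lim_{\eps\to0}\ \limsup_{N\to\infty}\frac{\log\bigl(N/n^*(N,\eps)\bigr)}{\log\log N}=0 .
\]
So every OT cost can be estimated from sublinearly many observations, but general costs are strictly harder than total variation. On the cube, Theorem~\ref{thm:euclid} gives
\[
 \inf_{\hat W}\ \sup_{\mu,\nu}\ \E\bigl|\hat W-W_p(\mu,\nu)\bigr|=o(n^{-1/d})\qquad\text{for }d>2p>2,
\]
which includes $W_2$ in every dimension $d\ge5$. Corollary~\ref{cor:design} transfers the results to \eqref{eq:effect}.

\subsection{Related Work}

Minimax lower bounds for estimating transport distances and costs are due to \citet{Liang2019}, \citet{NilesWeed2022} and \citet{Manole2024}. The plug-in estimator converges faster for separated measures \citep{Chizat2020,Manole2024,Hundrieser2024}. \citet{Kato2026} determine the dependence on the separation, again up to logarithms, and we use their midpoint coupling in Lemma~\ref{lem:sep}. Testing the exact null $\mu=\nu$ is polynomially easier than estimation \citep{DoBa2011,Lee2026}. Testing for relevant differences in Wasserstein distance goes back to \citet{Munk1998}.

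Several of our tools come from other areas. Lemma~\ref{lem:pin} is a variant of the pinning lemma \citep{Montanari2008,Raghavendra2012,CojaOghlan2018}. The division of the edges according to their expected load, with a gap between two thresholds, is borrowed from stochastic matching \citep{Behnezhad2020}, where the randomness is independent and its law is known. The summation by parts is analogous to the div--curl lemma of Murat and Tartar. The lower bound starts from moment matching for Poisson mixtures \citep{Wu2016} and uses nearly orthogonal directions as in the graph construction of \citet{Fischer2002}.

\subsection{Organization}

Section~\ref{sec:theory} states the results and Section~\ref{sec:disc} discusses their limitations. All proofs are in Appendix~\ref{app:proofs}.

\section{Theory: Minimax Risk}\label{sec:theory}

\subsection{Finite Ground Spaces}

Let $\Delta_N$ be the probability simplex, $\exp^{(k)}$ the $k$-fold iterated exponential, and $\log^*N$ the smallest $k$ with $\exp^{(k)}(1)\ge N$.

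\begin{theorem}\label{thm:finite}
There is an absolute constant $C$ with the following property. Let $\eps,\rho\in(0,1/2)$, $N\ge\exp^{(\lceil C/\eps\rceil)}(1/\rho)$ and $n\ge\rho N$. Then for every $c\in[0,1]^{N\times N}$ there is an estimator $\hat T$ with
\[
 \sup_{\mu,\nu\in\Delta_N}\E\bigl|\hat T-\OT_c(\mu,\nu)\bigr|\le\eps .
\]
In particular, the risk $O(1/\log^*N)$ is attainable for $n\ge N/\log^*N$.
\end{theorem}

\begin{remark}[Plug-in estimator]
Take the discrete metric and let $\mu=\nu$ be uniform. If $n=o(N)$, the empirical OT cost tends to $1$, although the true cost is $0$.
\end{remark}

The factor gained in Theorem~\ref{thm:finite} cannot be replaced by a fixed power of $\log N$.

\begin{theorem}\label{thm:lower}
For every $\gamma>0$ there is $\eps>0$ such that, for all large $N$, there is a metric $c\le1$ on $N$ points with
\[
 \inf_{\hat T}\sup_{\mu,\nu\in\Delta_N}\E\bigl|\hat T-\OT_c(\mu,\nu)\bigr|\ge\eps
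 \qquad\text{for all }n\le N/(\log N)^\gamma .
\]
\end{theorem}

\subsection{Euclidean Ground Spaces}

\begin{theorem}\label{thm:euclid}
Let $p\ge1$ and $d>2p$. There are estimators $\hat W_n$ and numbers $\eta_n\to0$ such that, for all probability measures $\mu,\nu$ on $[0,1]^d$,
\[
 \E\bigl|\hat W_n-W_p(\mu,\nu)\bigr|\le
 \begin{cases}
  \eta_n\,n^{-1/d}, & p>1,\\
  \eta_n\,\bigl(n^{-1/d}+W_1(\mu,\nu)\bigr), & p=1.
 \end{cases}
\]
\end{theorem}

The plug-in estimator satisfies neither bound, since its error is of exact order $n^{-1/d}$ when $\mu=\nu$ is uniform.

\subsection{Factorial Designs}

\begin{corollary}\label{cor:design}
For every design $L$ there are estimators $\hat\Theta$ for which the following bounds hold for all $\mu^1,\dots,\mu^\K$.
\begin{itemize}
\item[a)] On a metric space with $N$ points and diameter at most $1$, and for $n_\star\ge N/\log^*N$, we have $\E|\hat\Theta-\Theta_L(\mu)|\le C\|L\|/\log^*N$, with $C$ absolute.
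\item[b)] On $[0,1]^d$ with $d\ge3$, we have $\E|\hat\Theta-\Theta_L(\mu)|\le\eta_{n_\star}\bigl(\|L\|\,n_\star^{-1/d}+\Theta_L(\mu)\bigr)$.
\end{itemize}
\end{corollary}

\begin{example}[Relevant effects]
In the setting of b), fix $L$ and $\theta>0$, and test $\Theta_L\le\Delta$ against $\Theta_L\ge(1+\theta)\Delta$. Reject if $\hat\Theta>(1+\theta/2)\Delta$. By Markov's inequality, both error probabilities tend to zero uniformly as soon as $\Delta\ge\eta_{n_\star}^{1/2}n_\star^{-1/d}$. Hence $o(\Delta^{-d})$ observations per group suffice. At such sample sizes the bias of the plug-in estimator can exceed $\Delta$ by an unbounded factor.
\end{example}

\section{Discussion}\label{sec:disc}

Our results concern the information in the data. The estimators come from the minimax theorem, and the gains we prove are far too small to matter at practical sample sizes. Finding an efficient estimator remains open. So does the exact order of $n^*(N,\eps)$ for fixed $\eps$: the gain over $N$ lies between an iterated logarithm and a small power of $\log N$. The proof of Theorem~\ref{thm:euclid} gives no explicit rate for $\eta_n$. For $p=1$ the theorem makes no claim about the uniform additive error, and the critical case $d=2p$ is not covered.

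\appendix
\section{Proofs}\label{app:proofs}

Constants $C$ may change from line to line. A quantity is \emph{tame} in some parameters if it is at most $\exp^{(C)}(x)$, where $x\ge2$ bounds the parameters and $C$ is absolute.

Both upper bounds will be reduced to problems with a finite sample space, a compact parameter set and a continuous target. By the minimax theorem, the minimax risk of such a problem is the supremum of the Bayes risks. We may therefore assume that $(\mu,\nu)$ is drawn from a known prior, and $\E$ includes this randomness.

Let $F$ be an integrable random variable and $\D$ a $\sigma$-field. Breaking ties with an independent uniform variable, we can choose an event $A$ with $\P(A\mid\D)=1/2$ such that $F\le\med(F\mid\D)$ on $A$ and $F\ge\med(F\mid\D)$ off $A$. We call $A$ a \emph{lower half} and its complement an \emph{upper half}. For either half write $\P_A=\P(\,\cdot\mid\D,A)$ and $\E_A=2\E[\,\cdot\,\I_A\mid\D]$. Then
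\begin{equation}\label{eq:median}
 \E|F-\med(F\mid\D)|=|\E F-\E\,\E_AF|,
\end{equation}
and $\E\,\E_AX\le2\E X$ for every $X\ge0$.

\subsection{Side Information Does Not Change Local Posteriors}

Fix integers $K,K'\ge1$. A \emph{label} with intensity $\lambda\ge0$ is a variable $\sigma=\min(Z,K')$ with $Z\sim\Poi(K\lambda)$. Labels are the counts of a large virtual sample and are never observed.

\begin{lemma}\label{lem:unb}
For $\eta,\delta\in(0,1)$ there are functions $g_0,\dots,g_{K'}$ on $\{0,1,\dots\}$, with supremum norms tame in $K,K',1/\eta,1/\delta$, such that $|\E g_a(Y)-\P(\sigma=a)|\le\delta$ for all $a$ and all $\lambda\ge0$, where $Y\sim\Poi(\eta\lambda)$.
\end{lemma}

\begin{proof}
Let $L_j$ be the Laguerre polynomials and put
\[
 l_j(\lambda)=e^{-\eta\lambda}L_j(2\eta\lambda)=\E\Bigl[\tbinom jY(-2)^Y\Bigr].
\]
The integrand is bounded by $3^j$. We use the classical facts that $|L_j(x)|\le e^{x/2}$ for $x\ge0$ and $\sum_jL_j(x)z^j=(1-z)^{-1}e^{-xz/(1-z)}$ for $|z|<1$. For complex $w$ with $|w|=1/2$ let $\theta=K(1-w)/\eta$ and $z=(\theta-1)/(\theta+1)$. Then $1-|z|^2=4\operatorname{Re}\theta/|\theta+1|^2\ge\eta/(4K)$ and
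\[
 \E w^Z=e^{-\theta\eta\lambda}=(1-z)\sum_{j\ge0}z^jl_j(\lambda).
\]
For $a<K'$, Cauchy's formula on $|w|=1/2$ gives $\P(\sigma=a)=\sum_jb_{aj}l_j(\lambda)$ with real coefficients $|b_{aj}|\le2^{K'}e^{-j\eta/(8K)}$. Since $|l_j|\le1$, a tame number of terms approximates this within $\delta/K'$, uniformly in $\lambda$. This defines $g_a$, and we put $g_{K'}=1-\sum_{a<K'}g_a$.
\end{proof}

Now consider finitely many \emph{cells} $z$ with random intensities $\lambda_z$, and a $\sigma$-field $\mathcal F$. Given $\lambda$ and $\mathcal F$, let $\sigma_z$ be labels with intensities $\lambda_z$ and let $Y_z$ be Poisson processes with rates $\lambda_z$, all independent. Let $\tau$ be uniform on $[0,t]$ and independent of everything else. Let $\D$ be generated by $\mathcal F$, $\tau$ and the processes up to time $\tau$.

Let $V_1,V_2,\dots$ be at most $N$ sets of cells, called \emph{windows}. We assume that they are $\mathcal F$-measurable, that each has at most $s$ cells, and that each cell lies in at most $s$ of them. We write $\sigma_V=(\sigma_z)_{z\in V}$.

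\begin{lemma}\label{lem:pin}
For $\delta\in(0,1)$ there is $\beta>0$, with $1/\beta$ tame in $K,K',s,1/t,1/\delta$ and depending on nothing else, such that the following holds.
\begin{itemize}
\item[a)] For every random variable $S$ with at most $e^{\beta N}$ values,
\[
 \E\sum_j\bigl\|\P(\sigma_{V_j}\in\cdot\mid\D,S)-\P(\sigma_{V_j}\in\cdot\mid\D)\bigr\|_1\le\delta N .
\]
\item[b)] Let $u_j\in[0,1]$ be determined by $\D$ and $\sigma_{V_j}$. Let $B$ be a $\D$-measurable square matrix with $\|B\|_{\rm op}\le1$ and $\|B\|_{\rm HS}^2\le\beta\delta N/2$. Then $\E\|B(u-\E[u\mid\D])\|_1\le3\sqrt\delta\,N$.
\end{itemize}
\end{lemma}

\begin{proof}
a) We may assume that $S$ has at least two values. Let $I$ be the vector of all indicators $\I(\sigma_{V_j}=a)$. It has at most $\alpha N$ entries, where $\alpha=(K'+1)^s$. Put $\zeta=I-\E[I\mid\D]$. For each value $k$ of $S$ let $v_k$ be the sign vector of $\E[\zeta\,\I(S=k)\mid\D]$. Then $\|x\|_*=\max_k|\ip{v_k}{x}|$ is a $\D$-measurable seminorm bounded by $\|x\|_1$, and the left-hand side of a) equals $\E\ip{v_S}{\zeta}\le\E\|\zeta\|_*$.

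Let $\eta=\min(t,1)\delta^2/(9\alpha)$, and let $\D'\supset\D$ contain the processes up to time $\tau+\eta$. Let $H(u)$ be the expected squared $\ell^2$-norm of the conditional expectation of $I$ given $\mathcal F$ and the processes up to time $u$. It is increasing with values in $[0,N]$. Hence
\[
 \E\bigl\|\E[I\mid\D']-\E[I\mid\D]\bigr\|_2^2=\frac1t\int_0^t\bigl(H(u+\eta)-H(u)\bigr)\,du\le\frac{\eta N}t,
\]
and the expected $\ell^1$-norm of this difference is at most $\delta N/3$.

Apply Lemma~\ref{lem:unb} with accuracy $\delta'=\delta/(12s\alpha)$, and let $G\ge1$ bound the functions $g_a$. Define the $\D'$-measurable vector $\hat I_{j,a}=\prod_{z\in V_j}g_{a_z}(Y_z(\tau+\eta)-Y_z(\tau))$ and put $U=I-\hat I$. Then
\[
 \zeta=\bigl(\E[I\mid\D']-\E[I\mid\D]\bigr)+U-\E[U\mid\D'],
 \qquad\text{so}\qquad \E\|\zeta\|_*\le\delta N/3+2\E\|U\|_* .
\]
Given $\lambda$ and $\D$, the pairs formed by the label and the increment of a cell are independent. Each entry of $U$ has conditional mean at most $(1+\delta')^s-1\le2s\delta'$ in absolute value. At most $sN$ pairs enter $\ip{v_k}{U}$, and changing one of them changes it by at most $4s\alpha G^s$. By the bounded differences inequality and the usual bound for the maximum of sub-Gaussian variables,
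\[
 \E\|U\|_*\le\delta N/6+Cs\alpha G^s\sqrt{sN\cdot\beta N}.
\]
Choose $\beta$ so that the last term is at most $\delta N/6$.

b) Let $\tilde u=u-\E[u\mid\D]$, and let $\Pi$ project onto the right singular vectors of $B$ with singular value above $\sqrt\delta$. Then $\|B\tilde u\|_2\le\sqrt{\delta N}+\|\Pi\tilde u\|_2$, and $\Pi$ has rank at most $\beta N/2$. The unit sphere of its range has a $\D$-measurable $1/2$-net with at most $5^{\beta N/2}\le e^{\beta N}$ points. Let $S$ index a net point $v_S$ with $\|\Pi\tilde u\|_2\le2\ip{v_S}{\tilde u}$. By a),
\[
 \E\|\Pi\tilde u\|_2\le2\E\bigl\|\E[\tilde u\mid\D,S]\bigr\|_2\le2\sqrt{\delta N}.
\]
The claim follows from $\|\cdot\|_1\le\sqrt N\|\cdot\|_2$.
\end{proof}

\subsection{Upper Bound on Finite Spaces}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
It suffices to bound the Bayes risk by $C\eps$. The cells are two copies of the ground space, with intensities $\lambda=N\mu$ and $\lambda=N\nu$. For masses $m\ge0$ on the cells let
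\[
 \Phi(m)=\max\Bigl\{\ip g\Gamma:\ \Gamma\ge0,\ \sum_{e\ni x}\Gamma(e)\le m_x\text{ for all }x\Bigr\},\qquad g=1-c,
\]
where $e$ ranges over the edges between the two copies. Then $\OT_c(\mu,\nu)=1-\Phi(\lambda)/N$, and $\Phi$ is $1$-Lipschitz in $\ell^1$.

\emph{Step 1: Reduction to labels.} Use $\lceil\rho N/4\rceil$ observations from each sample as a pilot. Let $\hat\lambda$ be $N$ times its empirical frequencies, so that $\operatorname{Var}(\hat\lambda_z\mid\lambda)\le4\lambda_z/\rho$. Put $H=\lceil1/(\rho\eps^2)\rceil$, $K=\lceil\eps^{-2}\rceil$ and $K'=2HK$. Set $m_z=\hat\lambda_z$ if $\hat\lambda_z>H$, and $m_z=\sigma_z/K$ otherwise. Given $\lambda$,
\[
 \E|m_z-\lambda_z|\le\sqrt{\frac{4\lambda_z}{\rho}\cdot\frac{\lambda_z}H}+\sqrt{\frac{\lambda_z}K}+(\lambda_z-2H)_+\P(\hat\lambda_z\le H)\le C\eps(1+\lambda_z),
\]
by the Cauchy--Schwarz and Chebyshev inequalities. It therefore suffices to estimate $F=\Phi(m)$ within $C\eps N$.

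Split every cell with $\hat\lambda_z>H$ into $\lceil\hat\lambda_z/H\rceil$ identical vertices of equal mass, and keep every other cell as one vertex. This does not change $F$. There are now at most $3N$ vertices. Each has mass at most $2H$, which is either known from the pilot or determined by its own label. Let $\Gamma$ be a measurably chosen optimal plan on these vertices. Note that $\E\|\Gamma\|_1\le CN$.

\emph{Step 2: Separating the edges.} We run $q=\lceil1/\eps\rceil$ rounds. In each round we observe fresh Poisson processes with rates $\lambda_z$ up to a uniform time in $[0,\rho/(4q)]$. They can be simulated from the remaining observations, except with probability $Ce^{-\rho N/C}$. Let $\D_i$ be generated by the pilot and the first $i$ rounds. We define increasing $\D_i$-measurable edge sets $G_i$ with degrees at most $D_i$, starting from $G_0=\emptyset$ and $D_0=1$.

In round $i$ put $R_i=\lceil H^2D_{i-1}/\eps^2\rceil$. The window of a vertex consists of the unsplit cells within distance $R_i+1$ of it in $G_{i-1}$. Let $\beta_i$ be given by Lemma~\ref{lem:pin} for these at most $3N$ windows, with $\mathcal F=\D_{i-1}$, $s=(D_{i-1}+1)^{R_i+1}$ and $\delta=(\eps/H)^6$. Set
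\[
 G_i=G_{i-1}\cup\{e:\E[\Gamma(e)\mid\D_i]\ge\beta_i\delta\},\qquad D_i=D_{i-1}+\lceil2H/(\beta_i\delta)\rceil .
\]
Both $D_i$ and $1/\beta_i$ are tame in $D_{i-1},1/\eps,1/\rho$. The assumption on $N$ thus ensures $\beta_iN\ge1$ for all $i\le q$. Since the sets $G_i\setminus G_{i-1}$ are disjoint, we can fix $i$ with
\begin{equation}\label{eq:gap}
 \E\sum_{e\in G_i\setminus G_{i-1}}\Gamma(e)\le C\eps N .
\end{equation}
Write $\D=\D_i$, $G=G_{i-1}$, $R=R_i$, and let $\mathcal L$ be the complement of $G_i$. Let $A$ be an upper half for $F$ and put $\kappa=\E_A\Gamma$. By \eqref{eq:median} it remains to prove that
\begin{equation}\label{eq:goal}
 \E F\ge\E\ip g\kappa-C\eps N .
\end{equation}
Lemma~\ref{lem:pin}a) with $S=\I_A$ gives
\begin{equation}\label{eq:transfer1}
 \E\sum_x\bigl\|\P_A(\sigma_{V_x}\in\cdot)-\P(\sigma_{V_x}\in\cdot\mid\D)\bigr\|_1\le6\delta N .
\end{equation}

\emph{Step 3: A plan on $G$.} For an edge $e$ at $x$, let $\Gamma^x_r(e)$ be the $\P_A$-conditional expectation of $\Gamma(e)$ given the labels within $G$-distance $r$ of $x$. We view it as a function of these labels, equal to zero on $\P_A$-null patterns, and evaluate it whether or not $A$ occurs. It always satisfies
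\begin{equation}\label{eq:load}
 \sum_{e\ni x}\Gamma_r^x(e)\le m_x .
\end{equation}
Let $e=xy\in G$ and $r\ge1$. The $r$-balls around $x$ and $y$ both lie between the $(r-1)$-ball and the $(r+1)$-ball around $x$. By orthogonality of martingale increments,
\[
 \E_A\bigl(\Gamma^x_r(e)-\Gamma^y_r(e)\bigr)^2\le4\,\E_A\bigl[\Gamma^x_{r+1}(e)^2-\Gamma^x_{r-1}(e)^2\bigr].
\]
Summed over $e\in G$ and $1\le r\le R$, the right-hand side is at most $CH^2N$. As $|G|\le3D_{i-1}N$, we can fix $r\le R$ with $\E\,\E_A\sum_{e\in G}|\Gamma^x_r(e)-\Gamma^y_r(e)|\le C\eps N$. Put $\hat\Gamma(e)=\min(\Gamma^x_r(e),\Gamma^y_r(e))$ on $G$. The gain of $\hat\Gamma$ at a vertex is a function of its window and is at most $2H$. So \eqref{eq:transfer1} yields
\begin{equation}\label{eq:gainG}
 \E\sum_{e\in G}g(e)\hat\Gamma(e)\ge\E\sum_{e\in G}g(e)\kappa(e)-C\eps N .
\end{equation}

\emph{Step 4: A plan on $\mathcal L$.} Let $v_x=\sum_{e\in\mathcal L,\,e\ni x}\Gamma_r^x(e)$ and $\chi_x=\I(\E_Av_x\ge\eps)$. Put $u_x=v_x/\E_Av_x$ if $\chi_x=1$, and $u_x=0$ otherwise. Then $0\le u_x\le2H/\eps$ and $\E_Au=\chi$. On $\mathcal L$ define
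\[
 \hat\Gamma(xy)=\kappa(xy)\,u_xu_y .
\]
Let $B_1$ and $B_2$ be the symmetric matrices with entries $\kappa\I_{\mathcal L}$ and $g\kappa\I_{\mathcal L}$. Their entries are at most $2\beta_i\delta$ and their row sums are at most $2H$. Hence Lemma~\ref{lem:pin}b) applies to $B_k/(2H)$ and $\eps u/(2H)$. Together with \eqref{eq:transfer1} it gives
\begin{equation}\label{eq:B}
 \E\|B_k(u-\chi)\|_1\le CH^2\eps^{-1}\sqrt\delta\,N=C\eps^2N/H,\qquad k=1,2.
\end{equation}
The load of $\hat\Gamma$ on $\mathcal L$ at $x$ is $u_x(B_1u)_x\le v_x+u_x|(B_1(u-\chi))_x|$. By \eqref{eq:load} and \eqref{eq:B}, the plan $\hat\Gamma$ on $G\cup\mathcal L$ exceeds the masses $m$ by a total of at most $C\eps N$ in expectation. Its gain on $\mathcal L$ is
\[
 \tfrac12\ip u{B_2u}=\tfrac12\ip\chi{B_2\chi}+\tfrac12\ip{u+\chi}{B_2(u-\chi)} .
\]
The first term is at least $\sum_{e\in\mathcal L}g(e)\kappa(e)-3\eps N$. The second has expected absolute value at most $C\eps N$ by \eqref{eq:B}. Now \eqref{eq:goal} follows from \eqref{eq:gap}, \eqref{eq:gainG} and the Lipschitz property of $\Phi$.
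\end{proof}

\subsection{Upper Bound on the Cube}

In this subsection $d>2p$. We use the bound of \citet[Theorem~1]{Fournier2015}: for $1\le q<d/2$, the empirical measure $\hat\mu$ of $n$ observations from any $\mu$ on $[0,1]^d$ satisfies
\begin{equation}\label{eq:FG}
 \E W_q^q(\hat\mu,\mu)\le C_{q,d}\,n^{-q/d}.
\end{equation}
The main step concerns measures that are close to each other.

\begin{proposition}\label{prop:local}
For every $M<\infty$, the minimax risk for estimating $W_p(\mu,\nu)$ over all pairs with $W_p(\mu,\nu)\le Mn^{-1/d}$ is $o(n^{-1/d})$.
\end{proposition}

\begin{proof}
We may work with $2n$ observations per sample. Fix $\eps\in(0,1)$. We show that the risk is at most $(C\eps+o(1))n^{-1/d}$, with $C$ depending only on $p$ and $d$.

\emph{Step 1: Reduction to known masses and hidden positions.} Let $\ell$ be a large constant. Divide the cube into dyadic \emph{blocks} of side $h\in[\ell n^{-1/d},2\ell n^{-1/d})$, and each block into $b^d$ equal cubes, where $b=\lceil\ell/\eps\rceil$. Rounding to the centres of the small cubes changes $W_p$ by at most $C\eps n^{-1/d}$. So we may assume that $\mu,\nu$ live on these centres and are drawn from a prior under which $W_p\le(M+C)n^{-1/d}$. The cells are two copies of the set of centres, with intensities $n\mu$ and $n\nu$. Likewise, each block has one copy for $\mu$ and one for $\nu$.

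Use $n$ observations from each sample as a pilot, and let $a_Q$ be the pilot count of block $Q$. Put $\mu'=\sum_Q(a_Q/n)\mu(\cdot\mid Q)$. Leave the common mass of $\mu$ and $\mu'$ in place and match the rest inside successively larger dyadic cubes. This gives
\[
 \E W_p^p(\mu,\mu')\le C\sum_{j:\,2^{-j}\ge h}2^{-jp}\sqrt{2^{jd}/n}\le C\ell^{p-d/2}n^{-p/d},
\]
which is at most $\eps^pn^{-p/d}$ for large $\ell$.

Next, with constants $H,H',K,K'$, replace $\mu(\cdot\mid Q)$ by a probability vector $\varsigma_Q$ on the cells of $Q$, as follows.
\begin{itemize}
\item If $a_Q>H$, use the empirical distribution of the pilot in $Q$.
\item If $a_Q\le H$ and some block $Q'$ of either copy with $a_{Q'}>H'$ lies within sup-distance $a_{Q'}^{1/(2d)}$ of $Q$, counted in blocks, use a fixed vector.
\item Otherwise normalize the labels $(\sigma_z)_{z\in Q}$, using a fixed vector if they all vanish. Such a block is called \emph{hidden} if $a_Q\ge1$.
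\end{itemize}
Finally round $\varsigma_Q$ to multiples of $1/K$. We claim that
\[
 \frac1n\E\sum_Qa_Q\|\varsigma_Q-\mu(\cdot\mid Q)\|_1\le C\Bigl(\sqrt{\frac{b^d}H}+\frac H{\sqrt{H'}}+\sqrt{\frac{b^d}K}+\frac{HK}{K'}+\frac{b^d}K\Bigr).
\]
The first term covers the first case. The blocks of the second case have total count at most $CH\sum_{a_{Q'}>H'}a_{Q'}^{1/2}$, which gives the second term. In the third case let $\lambda_Q=n\mu(Q)$. The normalized uncapped counts $Z_z$ have expected error at most $2\sqrt{b^d/(K\lambda_Q)}$, independently of the pilot, and the cap is active with probability at most $K\lambda_Q/K'$. Summing over the at most $n$ blocks gives the next two terms. The last term is the rounding.

Choose $H,K$ large and then $H',K'$ large. Then $\mu^*=\sum_Q(a_Q/n)\varsigma_Q$ satisfies $\E W_p(\mu,\mu^*)\le2\eps n^{-1/d}$, and so does the analogous $\nu^*$. From now on these constants are fixed and $C$ may depend on them and on $M$. Put
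\[
 F=n\,W_p^p(\mu^*,\nu^*)/h^p,\qquad\text{so that}\qquad \E F\le Cn .
\]
Let $\omega$ be uniform on $\{0,\dots,2^n-1\}^d$ and independent of everything else. Let $\D$ be as in Lemma~\ref{lem:pin}, with $t=1/2$ and with $\mathcal F$ generated by the pilot and $\omega$. These data can be simulated from the observations, except with exponentially small probability. Since $|x^{1/p}-y^{1/p}|\le|x-y|^{1/p}$, it suffices to show that, for any sequence of priors,
\begin{equation}\label{eq:goal2}
 \E F\le\E\,\E_AF+o(n),
\end{equation}
where $A$ is a lower half for $F$.

\emph{Step 2: Plans and potentials.} Measure lengths in units of $h$ and index the blocks by points of $\mathbb Z^d$. Represent a block with $a_Q\ge1$ by $K$ \emph{tokens} $i$ of mass $a_i=a_Q/K$, placed according to $\varsigma_Q$. Tokens of $\mu^*$ are sources and tokens of $\nu^*$ are sinks. Their masses and blocks are known, and only the positions in hidden blocks are not. Let $|ij|$ be one plus the sup-distance between the blocks of $i$ and $j$. An edge $e=ij$ joins a source $i$ to a sink $j$. Its cost satisfies $c(e)\le C|e|^p\le C(1+c(e))$, and it varies by at most $C|e|^{p-1}$ as the labels vary.

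Choose an optimal plan $\Gamma$ and an optimal potential $f$ as functions of the pilot and the labels. With $\xi(ij)=f_i-f_j$ we have $\xi\le c$, with equality on the support of $\Gamma$. Put $\kappa=\E_A\Gamma$. This plan has the same marginals as $\Gamma$, so
\begin{equation}\label{eq:dual}
 F=\ip\xi\kappa .
\end{equation}
For a token $i$, let $i^+i^-$ be a shortest edge at $i$ in the support of $\Gamma$, and let $l_i=|i^+i^-|$. Then
\begin{equation}\label{eq:moments}
 \E\sum_e|e|^p\kappa(e)+\E\sum_ia_il_i^p\le Cn .
\end{equation}
Since $f_{i^-}\le f_i\le f_{i^+}$, any two tokens satisfy $f_i-f_j\le f_{i^+}-f_{j^-}\le c(i^+j^-)$. Therefore
\begin{equation}\label{eq:osc}
 |f_i-f_j|\le C\bigl(|ij|^p+l_i^p+l_j^p\bigr).
\end{equation}

\emph{Step 3: Local plans.} Below, $T,r,k,R$ are powers of two that do not depend on $n$. The \emph{$r$-boxes} are the cubes of $r^d$ blocks with corners in $\omega+r\mathbb Z^d$. They are nested. Let $E_r$ be the set of edges with both ends in one $r$-box. Since $\Gamma$ is independent of $\omega$ and $\P(e\notin E_r)\le d|e|/r$,
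\begin{equation}\label{eq:cross}
 \E\sum_{e\notin E_r}\kappa(e)\le Cn/r .
\end{equation}
For an $r$-box $V$ let $\sigma_V$ be the labels of its hidden blocks. Define $\Gamma_r(e)=\E_A[\Gamma(e)\mid\sigma_V]$ if $e$ lies in $V$. Put $\Gamma_r(e)=\kappa(e)$ on $\P_A$-null patterns and for $e\notin E_r$. As before, $\Gamma_r$ is evaluated whether or not $A$ occurs. Under $\P_A$ it is a martingale in $r$. Put
\[
 w_r=\Gamma_r-\kappa,\qquad \dv w(i)=\sum_{e\ni i}w(e).
\]
Then $w_r$ is supported on $E_r$, $\E_Aw_r=0$ and $\sum_{e\ni i}|w_r(e)|\le2a_i$.

In an $r$-box that contains a hidden block, all counts are at most $\max(H',r^{2d})$, by Step~1. In every other $r$-box, $w_r=0$ and the costs are known. We take the hidden cells of the $r$-boxes as windows; there are at most $n$ of them. Lemma~\ref{lem:pin}a) with $S=\I_A$ holds for every $\delta$ once $n$ is large. Hence, for fixed $r$,
\begin{equation}\label{eq:transfer2}
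 \E\sum_V\bigl\|\P_A(\sigma_V\in\cdot)-\P(\sigma_V\in\cdot\mid\D)\bigr\|_1=o(n).
\end{equation}
So for a sum over $r$-boxes of uniformly bounded functions of $(\D,\sigma_V)$, the expectations $\E$ and $\E\,\E_A$ differ by $o(n)$. This has two consequences.

First, $\E_A[c(e)\Gamma_R(e)]=\E_A[c(e)\Gamma(e)]$ for $e\in E_R$. For $e\notin E_R$ we have $c(e)\kappa(e)\le\E_A[c(e)\Gamma(e)]+C|e|^{p-1}\kappa(e)$. By H\"older's inequality, \eqref{eq:moments} and \eqref{eq:cross},
\begin{equation}\label{eq:cost}
 \E\ip c{\Gamma_R}\le\E\,\E_AF+CnR^{-1/p}+o(n).
\end{equation}
Second, for a token $i$ in the $R$-box $V$ we have, $\P_A$-almost surely, $\dv w_R(i)=\sum_{e\ni i,\,e\notin E_R}(\kappa(e)-\E_A[\Gamma(e)\mid\sigma_V])$. By \eqref{eq:cross},
\begin{equation}\label{eq:div}
 \E\|\dv w_R\|_1\le Cn/R+o(n).
\end{equation}

\emph{Step 4: Choice of scales.} It suffices to prove \eqref{eq:goal2} along a subsequence of any given subsequence. We may therefore assume that for every $r$ the three quantities
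\[
 \frac1n\E\sum_{|e|\le r}|e|^p\kappa(e),\qquad
 \frac1n\E\sum_ia_i\min(l_i,r)^p,\qquad
 \frac1n\E\sum_{e=ij}\frac{\E_A\Gamma_r(e)^2}{a_i}
\]
converge as $n\to\infty$. Their limits are bounded and increasing in $r$. Let $\psi(r)$ be the sum of the distances of the three limits from their suprema over $r$. Then $\psi(r)\to0$ as $r\to\infty$.

Take $2\le T\le r\le k$ and $R=k^{\lceil p\rceil+1}$. Constants written $C$ do not depend on these parameters. With $b_i=\min(l_i,R^2)^p-\min(l_i,T)^p$ we have
\begin{equation}\label{eq:tails}
 \E\sum_{|e|>T}|e|^p|w_R(e)|+\E\sum_ia_ib_i\le C\psi(T)n+o(n).
\end{equation}
Here we used $|e|\le R$ on $E_R$, $\E_A|w_R|\le2\kappa$ and \eqref{eq:transfer2}. Each source has at most $CT^d$ edges with $|e|\le T$. So the martingale property, the Cauchy--Schwarz inequality and \eqref{eq:transfer2} give
\begin{equation}\label{eq:cauchy}
 \E\sum_{|e|\le T}|w_R(e)-w_r(e)|\le C\sqrt{T^d\psi(r)}\,n+o(n).
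\end{equation}
Call a token \emph{good} if $l_i\le R^2$ and \emph{bad} otherwise. Let $\mathcal G$ be the set of edges of $E_R$ with two good ends. Bad tokens have $R^{2p}\le2b_i$, so
\begin{equation}\label{eq:bad}
 R^{2p}\,\E\sum_{i\text{ bad}}a_i\le C\psi(T)n+o(n).
\end{equation}
We write $\ip\cdot\cdot_{\mathcal G}$ for sums restricted to $\mathcal G$. From \eqref{eq:dual}, $\xi\le c$ and $\Gamma_R\ge0$ we get
\[
 F\le\ip c{\Gamma_R}+\ip c\kappa_{E_R\setminus\mathcal G}-\ip\xi{w_R}_{\mathcal G}.
\]
By \eqref{eq:cost} and \eqref{eq:bad},
\begin{equation}\label{eq:main}
 \E F-\E\,\E_AF\le C\bigl(\psi(T)+1/k\bigr)n+\bigl|\E\ip\xi{w_R}_{\mathcal G}\bigr|+o(n).
\end{equation}

\emph{Step 5: The coarse potential as side information.} In every occupied $k$-box choose a token with minimal $l$. For each token $i$ let $\phi_i$ be the integer part of $f$ at the chosen token of its $k$-box. Put $u_i=f_i-\phi_i$ for good $i$ and $u_i=0$ for bad $i$. By \eqref{eq:osc},
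\begin{equation}\label{eq:u}
 |u_i|\le C(k^p+b_i)\le CR^{2p},
\end{equation}
and $|\phi_i-\phi_j|\le CR^{2p}$ for $ij\in\mathcal G$. Fix an integer $P\le CR^{2p}$ with $|\phi_i-\phi_j|<P/2$ on $\mathcal G$. Let $S$ list the values of $\phi$ modulo $P$, one for each $k$-box. For large $n$ at most $2n/k^d$ such boxes meet the cube, so $S$ takes at most $\exp(Cnk^{-d}\log k)$ values. Decompose
\[
 w_R=\bar w+\tilde w,\qquad \bar w=\E[w_R\mid\D,S].
\]
Both parts are supported on $E_R$ and have absolute sum at most $4a_i$ over the edges at $i$.

We first treat $\bar w$. For $e=ij\in\mathcal G$, \eqref{eq:osc} gives
\[
 |\xi(e)|\le C\bigl(T^p\,\I(|e|\le T)+|e|^p\,\I(|e|>T)+b_i+b_j\bigr).
\]
By \eqref{eq:tails}, \eqref{eq:cauchy} and Jensen's inequality,
\begin{equation}\label{eq:bar}
 \E|\ip\xi{\bar w}_{\mathcal G}|\le C\psi(T)n+CT^p\Bigl(\sqrt{T^d\psi(r)}\,n+\E\bigl\|\E[w_r\mid\D,S]\bigr\|_1\Bigr)+o(n).
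\end{equation}
Given $r$ and $\delta>0$, Lemma~\ref{lem:pin}a) applies to $S$ and the $r$-boxes for all sufficiently large $k$. With \eqref{eq:transfer2} and $\E_Aw_r=0$ it bounds the last expectation by $C_r\delta n+o(n)$, where $C_r$ does not depend on $k$ or $\delta$.

We now treat $\tilde w$. Let $J(ij)\in[-P/2,P/2)$ be congruent to $\phi_i-\phi_j$ modulo $P$, and let $\nabla u(ij)=u_i-u_j$. Then $\xi=J+\nabla u$ on $\mathcal G$, so
\[
 \ip\xi{\tilde w}_{\mathcal G}=\ip J{\tilde w}+\ip{\nabla u}{\tilde w}-\ip{J+\nabla u}{\tilde w}_{E_R\setminus\mathcal G}.
\]
The first term has mean zero, because $J$ is determined by $\D$ and $S$. The third is at most $CR^{2p}\sum_{i\text{ bad}}a_i$ in absolute value. For the second, summation by parts and \eqref{eq:u} give
\[
 |\ip{\nabla u}{\tilde w}|\le\sum_i|u_i|\,|\dv\tilde w(i)|\le Ck^p\|\dv\tilde w\|_1+C\sum_ia_ib_i .
\]
Since $\E\|\dv\tilde w\|_1\le2\E\|\dv w_R\|_1$, the bounds \eqref{eq:div}, \eqref{eq:tails} and \eqref{eq:bad} yield $|\E\ip\xi{\tilde w}_{\mathcal G}|\le C(\psi(T)+1/k)n+o(n)$.

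Inserting this and \eqref{eq:bar} into \eqref{eq:main}, we obtain
\[
 \limsup_n\frac{\E F-\E\,\E_AF}n\le C\Bigl(\psi(T)+T^{p+d/2}\sqrt{\psi(r)}+T^pC_r\delta+\frac1k\Bigr).
\]
Letting $k\to\infty$, $\delta\to0$, $r\to\infty$ and $T\to\infty$, in this order, proves \eqref{eq:goal2}.
\end{proof}

For separated measures the plug-in estimator suffices. Write $\upsilon=n^{-1/d}$, $W=W_p(\mu,\nu)$ and $\tilde W=W_p(\hat\mu,\hat\nu)$. The next bound is known \citep{Manole2024,Kato2026}. For completeness we include a proof by the midpoint coupling of Kato and Wang.

\begin{lemma}\label{lem:sep}
With $\alpha=\min(p,2)$ we have $\E|\tilde W^p-W^p|\le C(\upsilon^p+W^{p-\alpha}\upsilon^\alpha)$.
\end{lemma}

\begin{proof}
Bounded optimal potentials for $(\mu,\nu)$ give $\E(W^p-\tilde W^p)_+\le Cn^{-1/2}\le C\upsilon^p$. So it suffices to bound $\E\tilde W^p$ from above. Draw $n$ pairs $(X_i,Y_i')$ and $n$ pairs $(X_j',Y_j)$ independently from an optimal coupling, and match the two families of midpoints optimally. For matched $i,j$, let $x$ be the difference of the midpoints and $v$ the average of $X_i-Y_i'$ and $X_j'-Y_j$. Then $X_i-Y_j=v+x$ and $X_j'-Y_i'=v-x$, and
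\[
 \tfrac12\bigl(|v+x|^p+|v-x|^p\bigr)\le|v|^p+C|x|^p+C|v|^{p-\alpha}|x|^\alpha .
\]
Average over the matching and take expectations. The left-hand side is at least $\E\tilde W^p$. The mean of $|v|^p$ is at most $W^p$ by convexity, and the mean of $|x|^p$ is at most $C\upsilon^p$ by \eqref{eq:FG}. H\"older's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:euclid}]
Fix $M\ge2$ and $q\in(p,d/2)$. Let $\check W\in[0,2M\upsilon]$ be an estimator given by Proposition~\ref{prop:local} for the bound $2M$. Use $\tilde W$ if $\tilde W>M\upsilon$, and $\check W$ otherwise. Put $X=|\tilde W-W|$. By \eqref{eq:FG} and $W_p\le W_q$ we have $\E X^q\le C\upsilon^q$.

If we use $\tilde W$ although $W<M\upsilon/2$, or $\check W$ although $W>2M\upsilon$, then $X\ge M\upsilon/2$ and the error is at most $2X$. These cases contribute at most $CM^{1-q}\upsilon$. Using $\check W$ when $W\le2M\upsilon$ contributes $o(\upsilon)$. Finally let $W\ge M\upsilon/2$. For $p=1$ we have $\E X\le C\upsilon\le CW/M$. For $p>1$, Lemma~\ref{lem:sep} gives
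\[
 \E X\le W^{1-p}\,\E|\tilde W^p-W^p|\le CM^{1-\alpha}\upsilon .
\]
These constants do not depend on $M$. The theorem follows by letting $M\to\infty$ sufficiently slowly with $n$.
\end{proof}

\subsection{Lower Bound on Finite Spaces}

For real weights $\theta$ on a finite preordered set let
\[
 \val(\theta)=\max\{\ip f\theta:\ 0\le f\le1,\ f(v)\le f(v')\text{ whenever }v\preceq v'\}.
\]
This function is positively homogeneous and $1$-Lipschitz in $\ell^1$. The key fact is that it can separate two priors by a constant even when arbitrarily many of their moments agree.

\begin{lemma}\label{lem:gadget}
For all large $k$ there are a preordered set with $T\le e^{Ck\log k}$ elements, weights $\pi_v\ge0$ with sum at most $1$, and random vectors $s^0,s^1\in[-1,1]^T$ with the following properties. Their mixed moments agree up to degree $\sqrt k/C$. Almost surely, $\val((\pi_vs^1_v)_v)\ge0.12$ and $\val((\pi_vs^0_v)_v)\le0.02$.
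\end{lemma}

\begin{proof}
Let $\delta=10^{-3}$. By the Gilbert--Varshamov bound there is a binary linear code of length $k$ and dimension $\lfloor\delta^2k/4\rfloor$ whose dual distance exceeds $k/C$. View the code and one of its cosets as sets $\Omega_0,\Omega_1\subset\{\pm k^{-1/2}\}^k$. The uniform laws on these sets have the same moments up to degree $k/C$. By Hoeffding's inequality and a union bound over the code, the coset can be chosen so that $|\ip xy|\le\delta$ for all $x\in\Omega_1$ and $y\in\Omega_0$.

Let $\pi$ be the law of $u=(a,l)$, where $a\sim\mathcal N(0,10^6I_k)$ and $l$ is independent and uniform on $[0,2]$. The region $\{|a|\le10^5\sqrt k\}\times[0,2]$ has probability at least $1-\delta$. Partition it into $T\le e^{Ck\log k}$ sets $v$ of diameter at most $\delta$. Choose points $(a_v,l_v)\in v$ and let $\pi_v=\pi(v)$. Put
\[
 f^x(a,l)=\tfrac14\bigl(1+\sin\ip ax+l\bigr),
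\]
and declare $v\preceq v'$ if $f^x(a_v,l_v)\le f^x(a_{v'},l_{v'})$ for all $x\in\Omega_1$.

A slightly shrunk Taylor polynomial $\Psi$ of degree $C\sqrt k$ satisfies $|\Psi|\le1$ and $|\Psi-\sin|\le\delta$ on $[-10^5\sqrt k,10^5\sqrt k]$. Let $s^i_v=\Psi(\ip{a_v}x)$ with $x$ uniform on $\Omega_i$. Then the moments agree as claimed. For $x\in\Omega_1$, testing with $f^x$ gives a value of at least $\frac14\E\sin^2\ip ax-4\delta\ge0.12$.

Let $y\in\Omega_0$ and $s(u)=\sin\ip ay$. Let $u'$ be obtained from $u$ by moving $a$ half a period of the sine in direction $y$ and adding $8\delta$ to $l$. Then $s(u')=-s(u)$, and the laws of $u$ and $u'$ are within $6\delta$ in total variation. If $u\in v$ and $u'\in v'$, then $v\preceq v'$. Indeed, for $x\in\Omega_1$ the shift increases $4f^x$ by at least $4\delta$, and each of the two roundings changes it by at most $2\delta$.

Extend any admissible $f$ by zero outside the region. Then $f(u)\le f(u')$ except with probability $7\delta$. Therefore
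\[
 \E[f(u)s_+(u)]\le\E[f(u')s_-(u')]+7\delta\le\E[f(u)s_-(u)]+13\delta .
\]
Replacing $s$ by $s^0$ costs at most $2\delta$, so the value is at most $15\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Assume $\gamma\le1$, and put $t=\lfloor(\log N)^{\gamma/5}\rfloor$ and $\rho=t^{-4}/20$. An \emph{instance} consists of a preordered set, fixed weights $\nu\ge0$, and two priors for weights $\mu\ge0$ with $\E_0\|\mu\|_1=\E_1\|\mu\|_1$. Its \emph{gap} is $\E_1\val(\mu-\nu)-\E_0\val(\mu-\nu)$. Its \emph{leakage} is the $\ell^1$-distance between the two mixture laws of independent $\Poi(\rho\mu_v)$ counts.

Let $K_j=t^{(5/4)^j}$. For each fixed $j$ and large $N$ we construct an instance with at most $N_j$ elements such that
\begin{equation}\label{eq:inst}
 \text{gap}\ge N_j/C_j,\quad \|\nu\|_1+\E_i\|\mu\|_1\le C_jN_j,\quad \|\mu\|_1\le C_jt^4N_j,\quad \text{leakage}\le e^{-K_j},
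\end{equation}
where $C_j$ depends only on $j$.

\emph{Base case.} Take $N_0=1$ and $\nu=1$. Let $p_i$ be the value at $0$ of the $i$-th Lagrange polynomial for the nodes $1^4,\dots,t^4$. By Euler's products for $\sin$ and $\sinh$,
\[
 |p_i|\le\prod_{m\ge1,\,m\ne i}|1-i^4/m^4|^{-1}=\frac{4\pi i}{\sinh(\pi i)} .
\]
The signed measure $\delta_0-\sum_ip_i\delta_{i^4}$ annihilates polynomials of degree below $t$, and its total variation measure has bounded mass and first moment. Let priors $1$ and $0$ be its normalized positive and negative parts. On their supports $\val(\mu-1)=\mu-1+\I(\mu=0)$, so the gap is at least $1/C$. Expanding the Poisson probabilities in powers of $\mu$ bounds the leakage by $2\sum_{m\ge t}(2\rho t^4)^m/m!\le e^{-t}$.

\emph{Induction step.} Let $g$ be the gap of the $j$-th instance and $\bar v$ the midpoint of its two expected values. Apply Lemma~\ref{lem:gadget} with $k=\lfloor K_j^{2/3}\rfloor$. Put $M=Tt^9\le e^{K_j/8}$ and $N_{j+1}=2MN_j$. Below each element $v$ place $M_v=\lfloor M\pi_v\rfloor$ copies of the $j$-th instance, and give $v$ the weights $\mu_v=0$ and $\nu_v=M_v\bar v$. Under the new prior $i$, first draw $s^i$. Then every copy below $v$ independently uses its prior $1$ with probability $(1+s^i_v)/2$, and its prior $0$ otherwise.

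Given $f(v)$, a copy below $v$ contributes $f(v)$ times its own value. So the new value is $\val(\theta)$ on the set of Lemma~\ref{lem:gadget}, where $\theta_v$ is the sum of the values of the copies below $v$ minus $M_v\bar v$. Given $s^i$, its mean is $M_vgs^i_v/2$, and
\[
 \E\sum_v\bigl|\theta_v-\tfrac12Mg\pi_vs_v^i\bigr|\le Tg+C_jt^4N_j\sqrt{MT}=o(Mg).
\]
The new gap is therefore at least $Mg/40$. The mass bounds in \eqref{eq:inst} are immediate.

Given $s^i$, the counts of a copy below $v$ have law $\bar Q+s_v^iD$, where $\bar Q,D$ are fixed and $\|D\|_1\le e^{-K_j}/2$. Expand the product over all copies. The terms with at most $m=\lfloor\sqrt k/C\rfloor$ factors $D$ have the same expectation for $i=0,1$. Since $m\ge2K_j^{1/4}$, the new leakage is at most $(Me^{-K_j})^m\le e^{-K_{j+1}}$. This proves \eqref{eq:inst}.

\emph{Conclusion.} Let $j$ be the first index with $K_j\ge2\log N$. It is bounded in terms of $\gamma$, and $N_j\le e^{K_{j-1}/6}\le N^{1/3}$. Take $\lfloor N/(3N_j)\rfloor$ mutually incomparable, independent copies of this instance, all with the same prior $i$. The leakage is at most $1/N$ and the gap is at least $N/C_\gamma$. By Chebyshev's inequality, $\val(\mu-\nu)$ and $\|\mu\|_1$ are within $o(N)$ of their means with probability tending to one. Add two isolated elements with fixed weights so that $\E_i\|\mu\|_1=\|\nu\|_1\in[N,C_\gamma N]$. This shifts the value by a constant.

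Let $\bar\mu,\bar\nu$ be the normalized weights. With probability tending to one, $\val(\bar\mu-\bar\nu)$ is within $o(1)$ of a number depending on $i$, and the two numbers differ by at least $1/C_\gamma$. Also with probability tending to one, the Poisson counts contain more than $\rho N/2\ge N/(\log N)^\gamma$ independent draws from $\bar\mu$. So the laws of a sample of size $n$ under the two priors are at total variation distance $o(1)$.

Finally, place $\bar\mu$ and $\bar\nu$ on two disjoint copies of the preordered set, and add dummy points to obtain $N$ points. Let $x$ in the first copy and $y$ in the second have distance $1/2$ if $x\preceq y$. Let all other distinct points have distance $1$. This is a metric. Kantorovich--Rubinstein duality for the quasi-metric $\I(x\not\preceq y)$ gives $\OT_c(\bar\mu,\bar\nu)=\frac12+\frac12\val(\bar\mu-\bar\nu)$. An estimator with risk below a small constant $\eps(\gamma)$ would thus distinguish the two priors, which is impossible.
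\end{proof}

\subsection{Factorial Designs}

\begin{proof}[Proof of Corollary~\ref{cor:design}]
For a nonzero row $m$ let $l_m=\frac12\sum_k|L_{mk}|$ and $\nu_m^\pm=\sum_kL_{mk}^\pm\mu^k/l_m$. These are probability measures. For a metric cost, $\OT_c$ depends only on the difference of its arguments, so $\Theta_L(\mu)=\sum_ml_m\OT_c(\nu_m^+,\nu_m^-)$. To draw from $\nu_m^\pm$, select group $k$ with probability $L_{mk}^\pm/l_m$ and take its next unused observation. The two mixtures involve disjoint groups, so this gives two independent samples of size $n_\star$. Apply Theorem~\ref{thm:finite} or Theorem~\ref{thm:euclid} to each row and add the errors.
\end{proof}

\end{document}
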